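\documentclass{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\e}{\mathrm{e}}
\newcommand{\LO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\fS}{\mathfrak S}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}

\title{An asymptotic formula for the number of collisions\\ of digit sums in bases $2$ and $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove an asymptotic formula for the number of integers $n<N$ whose binary and ternary sums of digits agree. The main term is $N^{\eta}(\log N)^{-1/2}$, where $\eta=0.9815\ldots$, times a singular integral. This last factor has size $(\log N)^{o(1)}$, has a limit distribution, and is unbounded.
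\end{abstract}

\section{Introduction and main result}

The expansions of an integer in two multiplicatively independent bases should be unrelated, but it is hard to make this precise for integers whose digits are atypical. Let $s_q(n)$ be the sum of the base-$q$ digits of $n$. At one extreme, Senge and Straus~\cite{SS} proved that $s_2(n)+s_3(n)\to\infty$, and Stewart~\cite{St} gave a rate by means of linear forms in logarithms. At the other, Drmota~\cite{Dr} proved a local limit theorem for the pair $(s_2(n),s_3(n))$ around its mean.

Between these extremes lie the \emph{collisions}, the solutions of $s_2(n)=s_3(n)$. For $n<N$ the two digit sums have the different means $\sim\log N/\log4$ and $\sim\log N/\log 3$, so the study of
\[\mathcal C(N)=\#\{0\le n<N:s_2(n)=s_3(n)\}\]
is a problem of large deviations. Deshouillers, Habsieger, Laishram, and Landreau~\cite{DHLL} found many $n$ for which the difference is much smaller than usual, and La Bret\`eche, Stoll, and Tenenbaum~\cite{BST} showed that the ratios $s_2(n)/s_3(n)$ are dense in $\mathbb R^+$. That there are infinitely many collisions was proved by Spiegelhofer~\cite{Sp}.

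\begin{theorem*}[Spiegelhofer]
For every $\delta>0$ we have $\mathcal C(N)\gg N^{\log3/\log4-\delta}$, where $\log 3/\log 4=0.792\ldots$.
\end{theorem*}

The third open problem in~\cite{Sp} asks whether $\mathcal C(N)$ is asymptotic to a constant times a power of $N$. Subsequently, Drmota and Spiegelhofer~\cite{DS} showed that $(s_2(n),s_3(n))$ attains almost every value in $\mathbb N^2$. Jelinek~\cite{Je} treated all rational ratios and all pairs of multiplicatively independent bases. In our case his lower bound has the exponent $0.970\ldots$, which corresponds to moving only the ternary digit sum away from its mean.

In this paper we determine $\mathcal C(N)$ asymptotically. The convex function
\[P(z)=\log_2(1+e^z)+\log_3(1+e^{-z}+e^{-2z})-1\]
attains its minimum on $\mathbb R$ at $\beta=0.1962\ldots$. Put
\[\eta=P(\beta)=0.9815\ldots,\qquad \sigma^2=P''(\beta)=0.952\ldots.\]
Let $\alpha_2$ and $\alpha_3$ be the two logarithms in $P(\beta)$, so that $\eta=\alpha_2+\alpha_3-1$. Write $\omega_2(n)=e^{\beta s_2(n)}$ and $\omega_3(n)=e^{-\beta s_3(n)}$. For $q\in\{2,3\}$ let $m_q$ be the non-atomic measure on $[0,\infty)$ with
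\[m_q\bigl([hq^k,(h+1)q^k)\bigr)=\omega_q(h)q^{k\alpha_q}\qquad(h\ge0,\ k\in\mathbb Z).\]
We define the \emph{singular integral} by
\[\fS(N,K)=\int_{-K}^K\widehat m_2(N,\xi)\,\widehat m_3(N,-\xi)\,d\xi,
\qquad
\widehat m_q(u,\xi)=u^{-\alpha_q}\int_0^u e^{2\pi i\xi x/u}\,dm_q(x).\]
Since $\widehat m_q(qu,\xi)=\widehat m_q(u,\xi)$, we have $\fS(N,K)=\Phi_K(\log_2N,\log_3N)$ with a continuous real function $\Phi_K$ on $\mathbb T^2=(\mathbb R/\mathbb Z)^2$.

\begin{theorem}\label{thm_main}
Let $\cL=\log\log\log N$. As $N\to\infty$ we have, uniformly for $\exp\exp(\cL^3)\le K\le\sqrt N$,
\[\mathcal C(N)=\bigl(1+o(1)\bigr)\,\fS(N,K)\,\frac{N^\eta}{\sqrt{2\pi\sigma^2\log N}},\]
and $\lvert\log\fS(N,K)\rvert\le\cL^2$ for large $N$. In particular,
\[\mathcal C(N)=N^\eta(\log N)^{-1/2+o(1)}.\]
\end{theorem}

The answer to Spiegelhofer's question is therefore negative. One would next like to replace the singular integral by a continuous function of $(\log_2N,\log_3N)\bmod 1$, or at least by a bounded factor. This is possible in the mean, but not for all $N$. Write
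\[\mathcal R(N)=\mathcal C(N)N^{-\eta}\sqrt{2\pi\sigma^2\log N},\qquad
\mathsf M(f)=\limsup_{X\to\infty}\frac1{\log X}\sum_{N\le X}\frac{|f(N)|}N.\]

\begin{theorem}\label{thm_law}
As $K\to\infty$, we have $\mathsf M(\mathcal R-\fS(\cdot,K))\to0$, and $\Phi_K$ converges in $L^1(\mathbb T^2)$ to a function $\Phi$. With respect to logarithmic density, $\mathcal R(N)$ has the law of $\Phi$ as its limit distribution. The function $\Phi$ is positive almost everywhere and is not essentially bounded.
\end{theorem}

\begin{remarks}
By Theorem~\ref{thm_law}, the order of $\mathcal C(N)$ is $N^\eta/\sqrt{\log N}$ outside a set of arbitrarily small logarithmic density, and yet $\limsup\mathcal R(N)=\infty$. The cause is the existence of very close powers of $2$ and $3$. Similar resonances were used by Nazarov, Peres, and Shmerkin~\cite{NPS} to produce singular convolutions of Cantor measures.

According to~\cite{DHLL} there are about $4.83\cdot10^{10}$ collisions up to $N=10^{12}$. For this $N$ we have $N^\eta/\sqrt{2\pi\sigma^2\log N}\approx4.67\cdot 10^{10}$.

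The proof is ineffective, because it uses the Subspace Theorem. Its other deep inputs are Baker's theory and a theorem of Shmerkin~\cite{Sh}. Cheng, Fang, Ma, and Zhang~\cite{CFMZ} have used a related scheme for rational Bernoulli convolutions, where only one base is present. They also start from a subexponential bound given by Shmerkin's work and improve on it by means of entropy and the Subspace Theorem.
\end{remarks}

\noindent\textbf{Plan of the paper.}
Both theorems rest on Proposition~\ref{prp_aux}, a bound for the total weight of the frequencies that are large in both bases. It is proved in three steps, Propositions~\ref{prp_1}--\ref{prp_3}. We derive the theorems in Sections~\ref{sec_derive} and~\ref{sec_law}, carry out the steps in Sections~\ref{sec_1}--\ref{sec_3b}, and close with open problems.

\begin{notation}
We write $\e(x)=e^{2\pi ix}$. The representative of $x$ modulo $1$ in $[-\frac12,\frac12)$ is $\langle x\rangle$, and $\|x\|=|\langle x\rangle|$. The letter $q$ is always $2$ or $3$. The positive constants $c,C$ may change from line to line. They, and the implied constants, may depend on the fixed parameters $\lambda,\lambda',\gamma,\delta,\varepsilon$. Shannon entropy is denoted by $\HH$.
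\end{notation}

\section{Proofs}

Put
\[F_2(x,z)=1+e^z\e(x),\qquad F_3(x,z)=1+e^{-z}\e(-x)+e^{-2z}\e(-2x).\]
Then $F_q(x,\beta+2\pi i\tau)=F_q(x+\tau,\beta)$. Since $\beta\ne0$, the function
$\psi_q(x)=\log|F_q(0,\beta)/F_q(x,\beta)|$
is smooth, and $\psi_q(x)\asymp\|x\|^2$.

Integers that index scales will be called \emph{levels}. For an interval of levels $I=[a,b)$, where $a\ge0$, we put $|I|=b-a$ and write $(q,j)\in I$ if $2^a\le q^j<2^b$. The \emph{digits} of a real number $\theta$ are
\[\epsilon_{q,j}(\theta)=q\langle q^j\theta\rangle-\langle q^{j+1}\theta\rangle\in\{-1,0,1\}.\]
They satisfy
\begin{equation}\label{eqn_digits}
\langle q^j\theta\rangle=\sum_{0\le i<r}\epsilon_{q,j+i}(\theta)q^{-i-1}+q^{-r}\langle q^{j+r}\theta\rangle .
\end{equation}
Let $\nu_I(\theta)$ be the number of nonzero digits with $(q,j)\in I$, and set
\[\kappa_I(\theta)=\sum_{(q,j)\in I}\|q^j\theta\|,\qquad
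\psi_I^\tau(\theta)=\sum_{(q,j)\in I}\psi_q(q^j\theta+\tau).\]
The superscript $\tau$ is omitted when $\tau=0$. The function $\kappa_I$ is even and subadditive. A nonzero digit forces $\|q^j\theta\|\ge1/6$. Together with~\eqref{eqn_digits} this gives
\begin{equation}\label{eqn_compare}
\nu_I\le6\kappa_I,\qquad \kappa_I\ll\nu_I+1\ll\psi_I+1,
\end{equation}
and the same holds for each base separately. Changing $\theta$ by $\LO(2^{-b})$ changes $\psi_I^\tau$ by $\LO(1)$.

Write $\theta|_t=2^{-t}\lfloor2^t\theta\rfloor$. A \emph{path} on $I$ is a point $\theta\in2^{-b}\mathbb Z$, and its \emph{entry} is $\theta|_a$. Define
\[Z^\tau_\lambda(I)=\max_{\theta_0}\sum_{\substack{\theta\in2^{-b}\mathbb Z\\ \theta|_a=\theta_0}}e^{-\lambda\psi_I^\tau(\theta)},
\qquad g_\lambda(n)=1+\sup_{|I|\le n}\log Z_\lambda(I).\]
We have $Z_\lambda(I)\ge1$, and $Z_\lambda(I\cup I')\ll Z_\lambda(I)Z_\lambda(I')$ for adjacent intervals. Also, the integral of $2^be^{-\lambda\psi_I^\tau}$ over an interval of length $\LO(2^{-a})$ is $\ll Z_\lambda^\tau(I)$.

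\begin{proposition}\label{prp_aux}
For $0.97<\lambda\le1$ and $\varepsilon>0$ we have $g_\lambda(n)\ll(\log n)^\varepsilon$ as $n\to\infty$.
\end{proposition}

Two real numbers \emph{separate at level} $t$ if their distance lies in $(2^{-t-2},2^{-t-1}]$. In this case the value of $\kappa_{[t,t')}$ at their difference is at least
\[w(t,t')=\min\bigl\{\kappa_{[t,t')}(\theta):2^{-t-2}\le\theta\le2^{-t-1}\bigr\}.\]
We think of $w$ as the cost of branching at $t$. The proof of Proposition~\ref{prp_aux} has three steps.
\begin{enumerate}
\item ``Transversality'': the sums $Z^\tau_\lambda(I)$ grow subexponentially.
\item ``Rarity'': there are few levels at which branching is cheap.
\item ``Descent'': bounds for $g_\lambda$ on short intervals give much better bounds on long ones.
\end{enumerate}

\begin{proposition}\label{prp_1}
For fixed $\tau\in\mathbb R$ and $0.97\le\lambda\le1$, we have $Z^\tau_\lambda(I)\le e^{o(|I|)}$ as $|I|\to\infty$.
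\end{proposition}

\begin{proposition}\label{prp_2}
\textup{(a)} Let $\delta>0$ and $D\ge1$. If $t\ge0$ runs through an interval of length at most $D$, then
\[\sum_te^{-\delta w(t,t+D)}\ll1.\]
\textup{(b)} Let $X$ be large, $1\le D\le X$, and $Y\ge0$. At most $YX^{-2}$ levels $t\in[0,Y]$ satisfy
\[w(t,t+D)<c\,\frac{\log D}{\log\log X}-1.\]
\end{proposition}

\begin{proposition}\label{prp_3}
Let $0.97\le\lambda<\lambda'\le1$ and $n\to\infty$.

\textup{(a)} With $\Gamma=g_\lambda(C\log n)+\log\log n$, we have $\log g_{\lambda'}(n)\ll\Gamma\log(2+\Gamma^{-1}\log n)$.

\textup{(b)} If $\log g_\lambda(n)\le(\log n)^{o(1)}$, then for each $\gamma>0$,
\[g_{\lambda'}(n)\ll(\log n)^{4\gamma}\,g_{\lambda'}\bigl(\exp((\log n)^{5\gamma})\bigr).\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prp_aux}]
By Proposition~\ref{prp_1} we have $g_{0.97}(n)=o(n)$. Proposition~\ref{prp_3}(a) gives $g_\lambda(n)\le n^{o(1)}$ for all $\lambda>0.97$. A second application gives $\log g_\lambda(n)\le(\log n)^{o(1)}$ for all $\lambda>0.97$. So the conclusion of (b) holds for all $\lambda'>0.97$. For $\gamma<1/25$ we have $4\gamma+25\gamma^2<5\gamma$, and induction on $n$ yields $g_{\lambda'}(n)\ll(\log n)^{5\gamma}$.
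\end{proof}

We need one numerical fact. Its binary part is a transfer operator estimate in the manner of Fouvry and Mauduit~\cite{FM}.

\begin{lemma}\label{lem_L1}
Let $\gamma_2=0.546$ and $\gamma_3=0.486$. Uniformly for $\tau\in\mathbb R$, $0<\lambda\le1$, and $k\ge0$,
\[\int_0^1\exp\Bigl(-\lambda\sum_{j<k}\psi_q(q^jx+\tau)\Bigr)dx\ll q^{-\lambda\gamma_qk}.\]
\end{lemma}
\begin{proof}
By H\"older's inequality we may take $\lambda=1$. We use that $\beta<0.2$. For $q=3$, put $y=e^{-\beta}$. By Cauchy--Schwarz and Parseval, the square of the integral is at most
\[\Bigl(\frac{1-y+y^2}{1+y+y^2}\Bigr)^k\le0.343^k\le3^{-2\gamma_3k}.\]
For $q=2$, put $f(x)=e^{-\psi_2(x+\tau)}$. Then $f(x)^2=A+B\cos2\pi(x+\tau)$, where $A=1-B=\frac12(1+\tanh^2(\beta/2))<0.505$. The integral equals $\int_0^1\Lambda^k1$ for the positive operator $\Lambda h(y)=\frac12\sum_{2x\equiv y}f(x)h(x)$. We have
\[(\Lambda1(y))^2=\tfrac12\Bigl(A+\sqrt{A^2-B^2\cos^2(\pi y+2\pi\tau)}\Bigr).\]
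The squared cosines at $y$ and $y+\frac12$ add up to $1$. Cauchy--Schwarz and concavity therefore give
\[(\Lambda^21)^2\le\tfrac12A\Bigl(A+\sqrt{A^2-B^2/2}\Bigr)<0.22<2^{-4\gamma_2}.\qedhere\]
\end{proof}

\subsection{Deriving Theorem~\ref{thm_main} from Propositions~\ref{prp_aux}--\ref{prp_2}}\label{sec_derive}

In this section and the next, $N$ is a large integer and $a=\lceil\log_2N\rceil$. For $k\ge0$ and $\Delta\ge1$ put
\[\cT(k,\Delta)=2^k\int_{2^{\Delta-k}\le|\theta|\le1/2}e^{-0.99\psi_{[0,k)}(\theta)}\,d\theta,\]
and let $\cT(k)$ be the same expression with the integral taken over $|\theta|\le1/2$.

\begin{lemma}\label{lem_tail}
\textup{(a)} For $k\le a$ we have $\cT(k)\ll\exp(\cL^{1/4})$. If $\log\Delta\ge\cL^{3/2}$, then also $\cT(k,\Delta)\ll\cL\exp(-c\log\Delta/\cL)$.

\textup{(b)} Uniformly in $Y\ge1$, the mean value of $\cT(k)$ over $k\le Y$ is bounded, and that of $\cT(k,\Delta)$ tends to $0$ as $\Delta\to\infty$.
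\end{lemma}
\begin{proof}
By~\eqref{eqn_compare}, the range $2^{-t-2}\le|\theta|\le2^{-t-1}$, where $0\le t<k$, contributes $\ll Z_{0.98}([t,k))e^{-2\delta w(t,k)}$, with an absolute $\delta>0$. For a power of two $D\le k$, let $w_D(k)$ be the minimum of $w(t,t+D)$ over $t\ge0$ with $D\le k-t<2D$. Propositions~\ref{prp_aux} and~\ref{prp_2}(a) give
\[\cT(k,\Delta)\ll\sum_{\Delta/2<D\le k}\exp\bigl((\log D)^{1/10}-\delta w_D(k)\bigr),\]
where $D$ runs through powers of two. Moreover $\cT(k)\ll1+\cT(k,1)$.

For (a), Proposition~\ref{prp_2}(b) with $X=Y=a$ has no exceptions, so $w_D(k)\ge c\log D/\cL-1$. The terms with $\log D\ge\cL^{5/4}$ are thus $\ll\exp(-c\log D/\cL)$. There are $\LO(\cL^{5/4})$ other terms, each $\ll\exp(\cL^{1/8})$.

For (b), take $X=D$. Then $w_D(k)\ge c\log D/\log\log D-1$ for all but $Y/D$ values $k\le Y$, if $D$ is large. The mean of the term with index $D$ is therefore $\ll\exp(-c\log D/\log\log D)$, which is summable over powers of two.
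\end{proof}

For an interval of integers $\mathcal N\subseteq[0,N)$ put
\[G_2(\theta,z)=\sum_{n\in\mathcal N}e^{zs_2(n)}\e(n\theta),\qquad
G_3(\theta,z)=\sum_{n\in\mathcal N}e^{-zs_3(n)}\e(-n\theta).\]

\begin{lemma}\label{lem_cutoff}
There is $\delta_0>0$ with the following property. Suppose that either
\begin{itemize}
\item[\textup{(i)}] $z=\beta+2\pi i\tau$ with $\tau\in\mathbb R$, and $\Xi=N^\eta$, or
\item[\textup{(ii)}] $|z-\beta|\le\delta_0$, $\tau=0$, and $\Xi=|N^{P(z)}|$.
\end{itemize}
Then for all $K\ge0$,
\[\int_{K/N\le|\theta|\le1/2}|G_2G_3|\,d\theta\ll\Xi\sum_{k\le a}2^{-(a-k)/4}\,2^k\int_{K/N-2^{-k}\le|\theta|\le1/2}e^{-0.99\psi^\tau_{[0,k)}(\theta)}\,d\theta.\]
\end{lemma}
\begin{proof}
The interval $\mathcal N$ is a difference of two initial segments. Each of these is a disjoint union of blocks $[hq^l,(h+1)q^l)$, at most $q-1$ for each $l$. The sum over a block has modulus
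\[|e^{\pm zs_q(h)}|\prod_{j<l}|F_q(q^j\theta,z)|.\]
The first factor is at most $|e^z|^{a-l}$ for $q=2$, and at most $1$ for $q=3$. In case (ii) we have
\[|F_q(x,z)/F_q(0,z)|\le\exp(-\psi_q(x)+C\delta_0\|x\|),\]
and for small $\delta_0$ the last term is absorbed by means of~\eqref{eqn_compare}. Since $e^\beta<2^{-0.86}F_2(0,\beta)$ and $\alpha_3>0.82$, we obtain in both cases
\[|G_2G_3|\ll N\Xi\sum_{k,k'\le a}2^{-0.85(a-k)-0.82(a-k')}
\prod_{j<k}e^{-0.99\psi_2(2^j\theta+\tau)}\prod_{3^j<2^{k'}}e^{-0.99\psi_3(3^j\theta+\tau)}.\]
Let $k_0=\min(k,k')$. On a dyadic interval of length $2^{-k_0}$, the function $\psi^\tau_{[0,k_0)}$ is constant up to $\LO(1)$. The remaining factors belong to a single base, and by Lemma~\ref{lem_L1} their product has mean $\ll2^{-0.48|k-k'|}$ on this interval. The lemma follows, because
\[N\,2^{-0.85(a-k)-0.82(a-k')-0.48|k-k'|}\ll2^{k_0}\,2^{-0.3(a-k)-0.3(a-k')}.\qedhere\]
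\end{proof}

\paragraph{The saddle point.}
Take $\mathcal N=[0,N)$, and put
\[S(z)=\sum_{n<N}e^{z(s_2(n)-s_3(n))}=\int_{-1/2}^{1/2}G_2G_3\,d\theta.\]
Then $\mathcal C(N)=\int_{-1/2}^{1/2}S(\beta+2\pi i\tau)\,d\tau$. Fix a small $\tau_0<\delta_0/(4\pi)$.

Let $\tau_0\le|\tau|\le1/2$. From $\tau=2(x+\tau)-(2x+\tau)$ we get $\psi_2(x+\tau)+\psi_2(2x+\tau)\gg\tau_0^2$, so that $\psi_I^\tau\gg|I|-1$. Also $\psi_I^\tau=\psi_I^{\tau'}+\LO(|\tau-\tau'|\,|I|)$. Applying Proposition~\ref{prp_1} with $\lambda=0.98$ to finitely many $\tau'$, we find $Z^\tau_{0.99}(I)\ll e^{-c|I|}$, uniformly in $\tau$. Lemma~\ref{lem_cutoff} now gives $S(\beta+2\pi i\tau)\ll N^{\eta-c}$.

In the disc $|z-\beta|\le\delta_0$, the analytic function $N^{-P(z)}S(z)$ is $\ll\exp(\cL^{1/4})$ by Lemmas~\ref{lem_tail} and~\ref{lem_cutoff}. By Cauchy's estimate, its value at $\beta+2\pi i\tau$, for $|\tau|\le\tau_0$, is
\[H(N)+\LO\bigl(|\tau|\exp(\cL^{1/4})\bigr),\qquad\text{where }H(N)=N^{-\eta}S(\beta).\]
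Since $P(\beta+2\pi i\tau)=\eta-2\pi^2\sigma^2\tau^2+\LO(|\tau|^3)$, Laplace's method yields
\begin{equation}\label{eqn_saddle}
\mathcal R(N)=H(N)+\LO\bigl((\log N)^{-1/3}\bigr).
\end{equation}

\paragraph{The singular integral.}
For $K\ge16$ put $\Delta=\lfloor\frac14\log_2K\rfloor$ and
\[\cE(N,K)=\sum_{0\le i\le\min(\Delta,a)}2^{-i/4}\cT(a-i,\Delta)+\sum_{\Delta<i\le a}2^{-i/4}\cT(a-i).\]
By Lemma~\ref{lem_cutoff} we have, for every $\mathcal N$ and $z=\beta$,
\begin{equation}\label{eqn_minor}
\int_{K/N\le|\theta|\le1/2}|G_2G_3|\,d\theta\ll N^\eta\cE(N,K).
\end{equation}
The restriction of $m_q$ to $[n,n+1)$ is $\omega_q(n)$ times a translate of its restriction to $[0,1)$, which is a probability measure. For $\mathcal N=[0,N)$ it follows that
\[\widehat m_2(N,N\theta)\,\widehat m_3(N,-N\theta)=N^{-\eta-1}G_2(\theta,\beta)G_3(\theta,\beta)\bigl(1+\LO(|\theta|)\bigr).\]
Hence, for $16\le K\le\sqrt N$,
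\begin{equation}\label{eqn_major}
H(N)=\fS(N,K)+\LO\bigl(\cE(N,K)+N^{-1/3}\bigr).
\end{equation}
If $K\ge\exp\exp(\cL^3)$, then Lemma~\ref{lem_tail}(a) shows that the error is $\ll\exp(-c\cL^2)$. We also know that $H(N)\ll\exp(\cL^{1/4})$. Theorem~\ref{thm_main} therefore follows from~\eqref{eqn_saddle}, \eqref{eqn_major}, and the lower bound
\begin{equation}\label{eqn_lower}
\log H(N)\ge-C\cL^{7/4},
\end{equation}
which we prove next.

\paragraph{The lower bound.}
Let $k=a-1$, and let $l$ be minimal with $3^l\ge2^k$. Consider the probability distribution $p'(n)=3^{-l\alpha_3}\omega_3(n)$ on $[0,3^l)$. Put $\varrho_0=\tanh(\beta/2)$, and let $\Delta\le k/3$ be a positive integer. Let $p_\varrho$ be the distribution on $[0,2^k)$ with independent binary digits, where the top $3\Delta$ digits equal $1$ with probability $(1+\varrho)/2$ and the others with probability $(1+\varrho_0)/2$. The polynomial
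\[f(\varrho)=2^k\sum_np_\varrho(n)p'(n)\]
satisfies $f(\varrho_0)\ll H(N)$.

A digit with parameter $\varrho$ contributes a factor of modulus $|\cos\pi x+i\varrho\sin\pi x|$ to the Fourier transform of $p_\varrho$. For $0\le\varrho\le\varrho_0$ this is at most $e^{-\psi_2(x)}$. For complex $\varrho$ within $\delta_1$ of $[0,\varrho_0]$, it is at most $\exp(-\psi_2(x)+C\delta_1\|x\|)$. For a small fixed $\delta_1$, Parseval's identity and~\eqref{eqn_compare} give $f(\varrho)\ll\cT(k)$ in this neighbourhood.

We compare $p_0$ with the uniform distribution on $[0,2^k)$. The latter would give the value $p'([0,2^k))\ge3^{-\alpha_3}>0.4$ in place of $f(0)$. For $|\theta|<2^{\Delta-k}$ the two Fourier transforms differ by $\LO(2^{-2\Delta})$. So
\[f(0)\ge0.4-2\cT(k,\Delta)-\LO(2^{-\Delta}).\]
Since $p_{\varrho_0}\ge C^{-\Delta}p_0$, we have shown for large $\Delta$ that
\begin{equation}\label{eqn_positive}
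\cT(a-1,\Delta)\le1/20\quad\text{implies}\quad f(0)\ge1/4\ \text{ and }\ H(N)\ge C^{-\Delta}.
\end{equation}

Now take $\Delta=\lceil\exp(\cL^{3/2})\rceil$. Then $f(0)\ge1/4$ by Lemma~\ref{lem_tail}(a). On the segment $[\varrho_0-1/\Delta,\varrho_0]$ we have $p_\varrho\ll p_{\varrho_0}$, so $f\ll H(N)$ there. In the $\delta_1$-neighbourhood of $[0,\varrho_0]$, slit along this segment, the slit has harmonic measure $\mathfrak h\gg1/\log\Delta$ as seen from $0$. The two-constants theorem gives
\[1\ll H(N)^{\mathfrak h}\exp(\cL^{1/4}).\]
This proves~\eqref{eqn_lower} and Theorem~\ref{thm_main}.\qed

\subsection{The limit distribution --- proof of Theorem~\ref{thm_law}}\label{sec_law}

By Lemma~\ref{lem_tail}(b) we have $\mathsf M(\cE(\cdot,K))\to0$ as $K\to\infty$. Thus~\eqref{eqn_saddle} and~\eqref{eqn_major} give $\mathsf M(\mathcal R-\fS(\cdot,K))\to0$. The points $(\log_2N,\log_3N)$ are equidistributed in $\mathbb T^2$ with respect to logarithmic density, so
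\[\|\Phi_K-\Phi_{K'}\|_1=\mathsf M\bigl(\fS(\cdot,K)-\fS(\cdot,K')\bigr).\]
Hence $\Phi_K$ has a limit $\Phi$ in $L^1$, whose law is the limit distribution of $\mathcal R$ and of $H$. The hypothesis of~\eqref{eqn_positive} fails on a set whose upper logarithmic density tends to $0$ as $\Delta\to\infty$. So $\Phi>0$ almost everywhere.

It remains to show that $\Phi\notin L^\infty$. The law of $y-x\bmod1$ under $m_2\times m_3$ on $[0,1)^2$ has no atoms. It is not Lebesgue measure, since its first Fourier coefficient has modulus $\exp\bigl(-\sum_q\sum_{j\ge1}\psi_q(q^{-j})\bigr)>0$. So there is a smooth $\chi\ge0$, with compact support in $(0,1)$ and integral $1$, such that
\begin{equation}\label{eqn_gain}
\sum_{k\in\{0,1\}}\iint_{[0,1)^2}\chi(k+y-x)\,dm_2(x)\,dm_3(y)=1+c_1,\qquad c_1>0.
\end{equation}
Let $\delta>0$ be small in terms of $\chi$, and put $B=[1-\delta,1)$. With the Fej\'er kernel $\phi_K(x)=\int_{-K}^K(1-|\xi|/K)\e(\xi x)\,d\xi\ge0$, define
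\begin{align*}
H_B(N)&=N^{-\eta}\sum_{n\in NB}\omega_2(n)\omega_3(n),\\
\Psi_K(u,v)&=u^{-\alpha_2}v^{-\alpha_3}\int_{uB}\int_{vB}\phi_K\Bigl(\frac xu-\frac yv\Bigr)dm_3(y)\,dm_2(x).
\end{align*}
The Fej\'er weight is an average of sharp cutoffs, and~\eqref{eqn_minor} applies to $\mathcal N=NB\cap\mathbb Z$. As above, it follows that $\Psi_K$, regarded as a function of $(\log_2u,\log_3v)\in\mathbb T^2$, converges in $L^1$ to a function $\Psi$ whose law is the limit distribution of $H_B$.

Suppose that $\Phi\in L^\infty$. Since $H_B\le H$, the essential supremum $A$ of $\Psi$ is finite. Fix $N$ for the moment. Letting the kernel concentrate and using Fatou's lemma, we obtain
\[\liminf_{K\to\infty}\int\Psi_K\bigl(u,u(1+z/N)\bigr)\chi(z)\,dz\ge W(u),\]
where
\[W(u)=u^{-\alpha_2}\int_{uB}\int_0^\infty\chi\Bigl(\frac{N(y-x)}x\Bigr)\Bigl(\frac{uy}x\Bigr)^{-\alpha_3}\frac{Nuy}{x^2}\,dm_3(y)\,dm_2(x).\]
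Integrating over $u$ shows that $W$ has mean at most $A$ on every interval. As $W$ is continuous and positive, we get $0<W(N)\le A$.

For $x\in NB$ and real $v$ we have $(N/x)\chi(vN/x)\ge\chi(v)-C\delta\mathbf 1_{[0,1]}(v)$, with $C$ depending only on $\chi$. Hence
\[W(N)\ge\bigl(1+\LO(1/N)\bigr)N^{-\eta}\int_{NB}\int\bigl(\chi-C\delta\mathbf 1_{[0,1]}\bigr)(y-x)\,dm_3(y)\,dm_2(x).\]
We split this integral into unit squares. Inserting $\e(k\theta)$ into $\int G_2G_3\,d\theta$ and using~\eqref{eqn_minor}, we have for $k\in\{0,1\}$ and fixed $K$
\[N^{-\eta}\sum_{n\in NB}\omega_2(n)\omega_3(n+k)=H_B(N)+\LO(\cE(N,K))+o(1).\]
Here boundary terms are negligible because $\omega_2(n)\omega_3(n')\ll N^{0.3}$. By~\eqref{eqn_gain},
\[A\ge(1+c_1-2C\delta)H_B(N)-\LO(\cE(N,K))-o(1).\]
For any $\varepsilon>0$, the integers $N$ with $H_B(N)>A-\varepsilon$ have positive lower logarithmic density. If $K$ is large, infinitely many of them also satisfy $\cE(N,K)<\varepsilon$. It follows that $A\ge(1+c_1-2C\delta)A$, which is false for small $\delta$.\qed

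\subsection{Subexponential growth --- proof of Proposition~\ref{prp_1}}\label{sec_1}

We use the following consequence of~\cite[Theorem~7.2 and Lemma~1.7]{Sh}, obtained by taking the $L^p$ exponent large. Let $k\ge1$. Let $\rho_q$ be the law of a number in $[0,1]$ whose digits in base $q^k$ are independent and identically distributed, no digit having probability greater than $q^{-kd_q}$. Then for every $\varepsilon>0$,
\begin{equation}\label{eqn_shmerkin}
(\rho_2\times\rho_3)\{(x,y):|y-ux-v|\le r\}\ll_{\rho_2,\rho_3,\varepsilon}r^{\min(1,d_2+d_3)-\varepsilon},
\end{equation}
uniformly for $0<r\le1$, $1\le u\le3$, and $v\in\mathbb R$. The separation hypothesis of that theorem holds, because distinct digit strings of length $n$ give points at least $q^{-kn}$ apart.

Give the digit $h<q^k$ the weight $\exp\bigl(-\lambda\sum_{j<k}\psi_q(q^{j-k}h+\tau)\bigr)\le1$. Let $q^{kd_q}$ be the sum of the weights, and normalize them to define $\rho_q$. Lemma~\ref{lem_L1} gives $d_q\le1-\lambda\gamma_q+\LO(1/k)$. As $0.97(\gamma_2+\gamma_3)>1$, we have $d_2+d_3<1$ for large $k$.

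Let $I=[a,b)$ and $n=|I|$, and let $j_q$ be the least $j$ with $q^j\ge2^a$. For a path $\theta$, let $J_q(\theta)$ be the cylinder in base $q^k$, of length $\asymp_k2^{-n}$, that contains $q^{j_q}\theta\bmod1$. Replacing each block of $k$ factors by the weight of the corresponding digit costs a bounded factor, independent of $k$. Hence
\[e^{-\lambda\psi^\tau_I(\theta)}\ll_k2^{n(d_2+d_3+\LO(1/k))}\rho_2(J_2(\theta))\,\rho_3(J_3(\theta)).\]
Fix the entry of $\theta$. Each rectangle $J_2\times J_3$ then arises from $\LO_k(1)$ paths. It lies within $\LO_k(2^{-n})$ of one of $\LO(1)$ lines of slope $3^{j_3}2^{-a}\in[1,3)$. By~\eqref{eqn_shmerkin} we get $Z^\tau_\lambda(I)\ll_{k,\tau,\varepsilon}2^{n(\varepsilon+\LO(1/k))}$, and $k$ and $\varepsilon$ are arbitrary.\qed

\subsection{Cheap levels are rare --- proof of Proposition~\ref{prp_2}}\label{sec_2}

We need two Diophantine results.

\begin{itemize}
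\item[(B)] (\cite{Ma}; see also~\cite[Theorem~1.1]{Bu}.) Let $h\ge1$, and let $x$ be a positive rational number with numerator and denominator at most $2^h$. If $i,j$ are integers with $|i|,|j|\le B$ and $2^i3^jx\ne1$, then
\[\log|2^i3^jx-1|\ge-Ch\log(2+B/h).\]
\item[(E)] (\cite[Theorem~2]{Ev}.) Let $x_1,\ldots,x_n$ be integers with no vanishing nonempty subsum. Let $[x]$ be the part of $|x|$ prime to $6$, and let $|\cdot|_v$ be the ordinary or the $2$-adic absolute value. Then
\[|x_1+\cdots+x_n|_v\gg_{n,\varepsilon}\frac{\max_i|x_i|_v}{[x_1]\cdots[x_n]\,\max_i|x_i|^{\varepsilon}}.\]
\end{itemize}

Let $\ell\ge1$ be an integer. We call a level $t\ge-1$ \emph{$(\ell,D)$-resonant} if some $\theta\in[2^{-t-2},2^{-t-1}]$ lies, for both values of $q$, within $2^{-t-D}$ of a fraction with denominator $q^j\le2^{t+\ell+2}$. This property persists when $\ell$ is increased or $D$ is decreased. By~\eqref{eqn_digits}, it holds if the digits of such a $\theta$ vanish on $[t+\ell,t+D)$. It also holds if two numbers separating at $t$ have the same digits on $[t+\ell,t+D)$. The next lemma is a form of Stewart's gap argument~\cite{St}.

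\begin{lemma}\label{lem_gap}
If $t$ and $\tilde t$ are $(\ell,D)$-resonant, then $|t-\tilde t|\le C_0\ell$ or $D\le C_0\ell\log(2+|t-\tilde t|/\ell)$. Here $C_0$ is an absolute constant.
\end{lemma}
\begin{proof}
We may assume that $D\ge4$. Write the fractions for $t$ as $u/2^{t+\ell+2}$ and $v/3^j$, with $j$ maximal, so that $0<u,v\ll2^\ell$. Their quotient is $1+\LO(2^{-D})$. Doing the same for $\tilde t$, we get
\[2^{\tilde t-t}3^{j-\tilde\jmath}\,\frac{u\tilde v}{v\tilde u}=1+\LO(2^{-D}).\]
If the left side equals $1$, then comparing powers of $2$ gives $|t-\tilde t|\ll\ell$. Otherwise apply (B).
\end{proof}

\paragraph{Proof of (b).}
Let $L=\lceil C_1\log X\rceil$, with $C_1$ large. Suppose that $t$ is not $(\ell,L\ell)$-resonant for any $\ell=L^j$ with $L\ell\le D$. Then every $\theta\in[2^{-t-2},2^{-t-1}]$ has a nonzero digit in each of the corresponding ranges $[t+\ell,t+L\ell)$. So $6w(t,t+D)\ge\lfloor\log D/\log L\rfloor$, and it is enough to count the resonant levels.

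Fix $\ell$. By Lemma~\ref{lem_gap}, two $(\ell,L\ell)$-resonant levels are at most $C_0\ell$ or at least $X^5$ apart. The level $-1$ is resonant, as $\theta=1$ shows. No level $t\in[0,C_0\ell]$ is resonant: the two fractions would differ by less than the reciprocal of the product of their denominators, so they would be equal to an integer, whereas $\theta\in[2^{-t-2},1/2]$. Hence $[0,Y]$ contains $\ll\ell YX^{-5}$ resonant levels. Summing over $\ell$ proves (b).

\paragraph{Proof of (a).}
For each $t$ choose a minimizer $\theta_t$ for $w(t,t+D)$. For $0\le i\le k$ and $2^k\le D$, put
\[c_t(i,k)=\nu_{[t+2^i,t+2^k)}(\theta_t).\]
Let $R$ be a positive integer. We take $A_0$ large in terms of $R$, and $k_0$ large in terms of both, and put $f(A)=\max(RA_0,\sqrt A)$. We claim that if $k\ge k_0$ and $2^{k+3}\le|t-\tilde t|<2^{k+4}$, then
\begin{equation}\label{eqn_pair}
c_t(k-A,k)+c_{\tilde t}(k-A,k)\ge f(A)\qquad\text{for }A_0\le A\le k.
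\end{equation}

Suppose first that the left side is less than $\sqrt A$. Then $c_t(i,i+B)=c_{\tilde t}(i,i+B)=0$ for some $B\ge\sqrt A-1$ and $k-A\le i\le k-B$. Both levels are therefore $(2^i,2^{i+B})$-resonant. Lemma~\ref{lem_gap} gives $2^B\ll A$, which is false for large $A$.

Suppose next that the left side is less than $RA_0$ for $A=A_0$. Put $Q=2^k$ and $\ell=2^{k-A_0}$. By~\eqref{eqn_digits}, we have $\theta_t=U_q+\LO(2^{-t-Q})$ for both $q$, where $U_q$ is a sum of at most $RA_0$ terms $uq^{-j}$. Each term is $\ll2^{-t}$, with an integer $0<|u|\le3\cdot2^\ell$ and with $2^t\le q^j\le3\cdot2^{t+Q}$. Define $\tilde U_q$ in the same way from $\theta_{\tilde t}$. Then
\begin{equation}\label{eqn_cross}
U_2\tilde U_3\asymp2^{-t-\tilde t},\qquad U_2\tilde U_3-\tilde U_2U_3\ll2^{-t-\tilde t-Q}.
\end{equation}
Multiply out the two products, obtaining two groups with $n\le2(RA_0)^2$ terms in all. The $2$-adic absolute values in the first group lie in $[2^{t-\ell-4},2^{t+Q+2}]$, and those in the second group lie in the corresponding interval for $\tilde t$. So any two from different groups differ by a factor of at least $2^Q$.

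After multiplication by a common number $2^i3^j$, the terms become integers $x$ with $|x|\le2^{20Q}$ and $[x]\le9\cdot2^{2\ell}$. As $A_0$ is large, we have $2\ell n\le Q/4$. Apply (E) with $\varepsilon=1/100$. For large $k$, every subfamily without vanishing subsums satisfies
\begin{equation}\label{eqn_evertse}
\Bigl|\sum x\Bigr|_v\ge2^{-Q/2}\max|x|_v.
\end{equation}
Consider a minimal vanishing subsum, remove its term of least $2$-adic absolute value, and apply~\eqref{eqn_evertse} $2$-adically to the rest. This shows that the subsum lies within one group. We may therefore delete minimal vanishing subsums, one after another, without changing the sum of either group. For the family that remains, \eqref{eqn_evertse} with the ordinary absolute value gives
\[|U_2\tilde U_3-\tilde U_2U_3|\ge2^{-Q/2}|U_2\tilde U_3|/n.\]
This contradicts~\eqref{eqn_cross} for large $k$, and~\eqref{eqn_pair} is proved.

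Now attach a sequence $k_0<k_1<\cdots<k_r$ to each $t$. Let $k_{i+1}$ be the least $k\ge k_i+A_0$ with $2^k\le D$ and $c_t(k_i,k)\ge f(k-k_i)/2$, and stop when there is none. Then
\[w(t,t+D)\ge\frac1{12}\sum_{i<r}f(k_{i+1}-k_i).\]
Let $t\ne\tilde t$ have the same sequence, and let $2^{k+3}\le|t-\tilde t|<2^{k+4}$. By~\eqref{eqn_pair}, either $k<k_0$ or $k_i\le k<k_i+A_0$ for some $i$. A set whose nonzero distances lie in $m$ dyadic ranges has at most $2^m$ elements, as one sees by repeated bisection. So at most $2^{k_0+3+(r+1)A_0}$ levels $t$ share a given sequence, and
\[\sum_te^{-\delta w(t,t+D)}\le2^{k_0+3+A_0}\sum_{r\ge0}\Bigl(2^{A_0}\sum_{A\ge A_0}e^{-\delta f(A)/12}\Bigr)^r.\]
The inner sum is at most $e^{-\delta RA_0/24}\sum_{A\ge1}e^{-\delta\sqrt A/24}$. For $R\ge24/\delta$ and large $A_0$, the bracket is at most $1/2$.\qed

\subsection{Chains of critical levels --- proof of Proposition~\ref{prp_3}(a)}\label{sec_3a}

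Let $I=[a,b)$ with $|I|\le n$, let $d\ge1$, and let $t_0\in[a,b]$. The \emph{chain} $t_0>t_1>\cdots>t_k$ of a path $\theta$ is defined as follows. Let $t_{i+1}$ be the largest $t\in[a,t_i-d]$ such that
\[w(t,t_i)\le2\kappa_{[t,t_i)}(\theta),\]
and stop when there is none. Then
\begin{equation}\label{eqn_chaincost}
\sum_{i<k}w(t_{i+1},t_i)\le2\kappa_{[a,t_0)}(\theta).
\end{equation}
The disjoint intervals $(t_i-d,t_i]\cap I$, for $0\le i\le k$, are the \emph{free blocks} of the chain. Let $U$ be their union.

\begin{lemma}\label{lem_chain}
If two paths with the same chain separate at a level $t\in I$ with $t\le t_0$, then $t\in U$.
\end{lemma}
\begin{proof}
Otherwise $t_{i+1}<t\le t_i-d$ for some $i<k$, or $a\le t\le t_i-d$ for $i=k$. For the two paths $\theta,\theta'$, the definition of the chain then gives
\[w(t,t_i)\le\kappa_{[t,t_i)}(\theta-\theta')\le\kappa_{[t,t_i)}(\theta)+\kappa_{[t,t_i)}(\theta')<w(t,t_i),\]
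which is absurd.
\end{proof}

Take $t_0=b$ and $d=\lceil C_1\log n\rceil$, with $C_1$ large. Consider the paths with a given entry and a given chain. By Lemma~\ref{lem_chain}, their truncation at the end of one free block leaves $\LO(1)$ possibilities for their truncation at the beginning of the next. The same holds before the first block and after the last. Summing block by block, we see that the sum of $e^{-\lambda\psi_I}$ over these paths is at most $Y^{k+1}$, where $Y=Ce^{g_\lambda(d)}$. By~\eqref{eqn_compare} and~\eqref{eqn_chaincost} there is $\delta=\delta(\lambda'-\lambda)>0$ such that
\begin{equation}\label{eqn_renewal}
Z_{\lambda'}(I)\ll Y\sum_{\text{chains}}\ \prod_{i<k}Ye^{-\delta w(t_{i+1},t_i)}.
\end{equation}
Proposition~\ref{prp_2}(a), applied in dyadic ranges, gives
\begin{equation}\label{eqn_column}
\sum_{a\le t<t'}e^{-\delta w(t,t')/2}\ll\log n\qquad(t'\le b).
\end{equation}

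Let $V$ be the set of $t\in I$ with $w(t,t+d)<w_0$, where $w_0$ is a large constant times $\Gamma$. By~\eqref{eqn_column}, the sum of $Ye^{-\delta w(t,t')}$ over $t\le t'-d$, $t\notin V$, is at most $1/2$. In~\eqref{eqn_renewal} we first choose which elements of $V$ occur among $t_1,\ldots,t_k$. Each of them contributes a factor at most $Y$. Each run of other elements, following $t_0$ or an element of $V$, contributes at most $2$. So $Z_{\lambda'}(I)\ll Y(1+2Y)^{|V|}$, that is,
\begin{equation}\label{eqn_V}
\log Z_{\lambda'}(I)\ll(1+|V|)\,g_\lambda(d).
\end{equation}

To bound $|V|$, choose a minimizer $\theta$ for $w(t,t+d)$ for each $t\in V$. Let $j_q$ be the least $j$ with $q^j\ge2^t$. Record the nearest integers to the two numbers $q^{j_q}\theta\asymp1$, and the two strings of digits of $\theta$ on $[t,t+d)$. By~\eqref{eqn_digits}, this record determines $3^{j_3}2^{-t}$ up to a factor $1+\LO(2^{-d})$. By (B) with $x=1$, distinct $t\in I$ therefore have distinct records when $C_1$ is large. A record has at most $2d$ digits, of which at most $6w_0$ are nonzero. Hence
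\[\log(1+|V|)\ll w_0\log(2+d/w_0).\]
Together with~\eqref{eqn_V}, this proves part (a).\qed

\subsection{Adding independent copies --- proof of Proposition~\ref{prp_3}(b)}\label{sec_3b}

The idea is that a path is determined by its digits in suitable windows, and that windows can be found in which few digits are nonzero. These digits can almost be recovered from the sum of many independent paths. This allows us to divide the known bound $g_\lambda(n)$ by the number of summands.

We use Gibbs' inequality: $\HH(X)\le\EE f(X)+\log\sum_xe^{-f(x)}$, with equality if the law of $X$ is proportional to $e^{-f}$. For a union $\cW$ of disjoint intervals of levels, let $\epsilon_{\cW}(\theta)$ be the string of digits of $\theta$ on $\cW$, and define $\kappa_{\cW}$ additively.

\begin{lemma}\label{lem_sum}
Let $X$ be a random path on $[a,b)$ with a fixed entry. Let $\cW\subseteq I'=[a,b')$, where $b'\le b$, and let $r\ge1$ be an integer with $2^r\ge g_\lambda(b-a)$. Then
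\[\HH(\epsilon_{\cW}(X))\le\lambda\,\EE\psi_{I'}(X)+\LO\bigl(r^{-1}\EE\kappa_{I'}(X)+r\,\EE\kappa_{\cW}(X)+1\bigr).\]
\end{lemma}
\begin{proof}
Let $\Sigma=X_1+\cdots+X_M$ be a sum of independent copies of $X$, where $M=2^i$ with $r<i\le2r$. Put $\Sigma'=\Sigma|_{b'}$. For an index $(q,j)$ write $p=p_{q,j}=\EE\|q^jX\|$.

The smooth function $\psi_q$ is bounded and satisfies $\psi_q(x+y)\le\psi_q(x)+\psi_q(y)+C\|x\|\|y\|$. Hence
\[\EE\psi_q(q^j\Sigma)\le M\,\EE\psi_q(q^jX)+C\min(1,M^2p^2).\]
The sum of $M^{-1}\min(1,M^2p^2)$ over all powers of two $M$ is at most $4p$. So we can choose $M$ in our range such that
\[\EE\psi_{I'}(\Sigma')\le M\,\EE\psi_{I'}(X)+\LO\bigl(Mr^{-1}\EE\kappa_{I'}(X)+1\bigr).\]
The path $\Sigma'$ has at most $M$ possible entries, and $\log(MZ_\lambda(I'))\ll M$. Gibbs' inequality gives
\begin{equation}\label{eqn_entropy_sum}
M^{-1}\HH(\Sigma')\le\lambda\,\EE\psi_{I'}(X)+\LO\bigl(r^{-1}\EE\kappa_{I'}(X)+1\bigr).
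\end{equation}

All but $\LO(1)$ indices $(q,j)\in\cW$ satisfy $q^j2^{-b'}\le1/100$. Fix such an index with $p>0$. Let $\epsilon=\epsilon_{q,j}(X_1)$, and let $\Omega$ be the event $\|q^j\Sigma'\|\ge1/20$. Markov's inequality gives $\PP(\epsilon\ne0)\le6p$ and $\PP(\Omega)\le25Mp$. If $\epsilon\ne0$ and $\Omega$ fails, then $\|q^j(\Sigma-X_1)\|\ge1/10$. By independence,
\[\PP(\epsilon\ne0,\ \Omega^{\mathrm c})\le\min(6p,60Mp^2).\]
We compare the conditional law of $\epsilon$ with the law that gives each of $\pm1$ the probability $1/(4M)$ on $\Omega$ and $p/4$ on $\Omega^{\mathrm c}$. This yields
\[\HH(\epsilon\mid\Sigma')\ll p\log M+\PP(\Omega)/M+\min(p,Mp^2)\log(4/p)+p\ll p\log M.\]
For the last step, distinguish the cases $p\ge M^{-2}$ and $p<M^{-2}$. Summing over the indices in $\cW$ and using symmetry, we obtain
\[M\,\HH(\epsilon_{\cW}(X))\le\HH(\Sigma')+M\,\HH(\epsilon_{\cW}(X_1)\mid\Sigma')
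\le\HH(\Sigma')+\LO\bigl(Mr\,\EE\kappa_{\cW}(X)+M\bigr).\]
The lemma now follows from~\eqref{eqn_entropy_sum}.
\end{proof}

For large $n$, set
\[r=\lceil(\log n)^\gamma\rceil,\qquad J=r^4,\qquad L=\lceil C_1\log n\rceil,\qquad d=L^J,\qquad \ell^*=L^{2J+1},\]
with $C_1$ large. By hypothesis we have $(\lambda'-\lambda)2^r\ge g_\lambda(n)$. Call an interval \emph{regular} if it contains no $(L^j,L^{j+1}/2)$-resonant level with $0\le j<2J$.

By Lemma~\ref{lem_gap}, for each $j$ the resonant levels in an interval of length $n$ lie within $C_0L^j$ of each other. Every interval of length at most $n$ can therefore be cut into $\LO(J)$ pieces, each regular or of length at most $\ell^*$. Since $\ell^*\le\exp((\log n)^{5\gamma})$, part (b) follows from submultiplicativity once we show that
\begin{equation}\label{eqn_regular}
Z_{\lambda'}(I)\ll\exp\bigl(g_{\lambda'}(\ell^*)\bigr)\qquad\text{for regular $I=[a,b)$ with $\ell^*<|I|\le n$.}
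\end{equation}

Fix an entry. The paths with $\psi_I>2^r$ contribute at most $e^{-(\lambda'-\lambda)2^r}Z_\lambda(I)\le1$. We classify the others by their chain, formed with the present $d$ and with $t_0=b-\ell^*$. Regularity forces a nonzero digit in each of $J$ ranges, so
\begin{equation}\label{eqn_J}
w(t,t+d)\ge J/6\qquad(t\in I).
\end{equation}
Fix a chain $t_0>\cdots>t_k$, and let $Z$ be the sum of $e^{-\lambda'\psi_I}$ over its class, assumed nonempty. Let $X$ be a random path in this class, with law proportional to $e^{-\lambda'\psi_I}$. Then
\[\log Z=\HH(X)-\lambda'\,\EE\psi_I(X).\]
Write $\mu(I_1)=\EE\kappa_{I_1}(X)$. Note that $\mu(I)\ll2^r$.

\paragraph{Choice of the windows.}
Start with $u=\min U$. There is $\ell=L^j$ with $J\le j<2J$ such that
\begin{equation}\label{eqn_light}
\mu\bigl([u+\ell,u+L\ell)\bigr)\le r^{-2}\bigl(1+\mu([u,u+\ell))\bigr),
\end{equation}
since otherwise $1+\mu(I)\ge(1+r^{-2})^J\ge e^{r^2/2}$. We call $[u,u+L\ell)$ a \emph{step} and $[u+\ell,u+L\ell)$ its \emph{window}. Repeat this with the least element of $U$ that is not yet covered, until $U$ is covered.

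The steps are disjoint, lie in $I$, and are longer than $d$. So there are at most $k+1$ of them. The last one contains $t_0$; let $b'$ be its right endpoint. Put $I'=[a,b')$, and let $\cW$ be the union of the windows. From~\eqref{eqn_chaincost}, \eqref{eqn_J}, and~\eqref{eqn_light} we obtain
\begin{equation}\label{eqn_small}
k\ll\mu(I')/J,\qquad\mu(\cW)\ll r^{-2}\bigl(\mu(I')+1\bigr).
\end{equation}

\paragraph{The windows almost determine the path.}
Suppose that two paths of the class have the same digits on $\cW$ and separate at a level $t\in I'$. Then $t$ lies in a step $[u,u+L\ell)$. This follows from Lemma~\ref{lem_chain} if $t\le t_0$, and from the choice of $b'$ otherwise.

If $t<u+\ell$, then $t$ is $(\ell,L\ell/2)$-resonant, which is excluded. If $u+\ell\le t\le u+L\ell-3$, then the binary digits with indices $t,t+1,t+2$ agree. By~\eqref{eqn_digits}, the number $2^t$ times the difference of the paths is then within $1/8$ of an integer, which contradicts separation at $t$. So $t$ is one of the last two levels of a step.

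Paths with a common entry cannot separate before level $a-1$. Among paths of the class with given digits on $\cW$, there thus occur at most $2k+3$ separation levels below $b'$. By repeated bisection, these paths have $\ll4^k$ truncations at $b'$. Hence
\[\HH(X|_{b'})\le\HH(\epsilon_{\cW}(X))+\LO(k+1).\]

\paragraph{Conclusion.}
Lemma~\ref{lem_sum}, together with~\eqref{eqn_small} and~\eqref{eqn_compare}, now gives for large $n$
\[\HH(X|_{b'})\le\lambda\,\EE\psi_{I'}(X)+\LO\bigl(\mu(I')/r+1\bigr)\le\frac{\lambda+\lambda'}2\,\EE\psi_{I'}(X)+\LO(1).\]
As $b-b'\le\ell^*$, Gibbs' inequality gives
\[\HH(X\mid X|_{b'})\le\lambda'\,\EE\psi_{[b',b)}(X)+g_{\lambda'}(\ell^*).\]
We add these bounds and use~\eqref{eqn_compare} and~\eqref{eqn_chaincost}. With some $\delta=\delta(\lambda'-\lambda)>0$, we obtain
\[\log Z\le g_{\lambda'}(\ell^*)-\delta\sum_{i<k}w(t_{i+1},t_i)+\LO(1).\]
By~\eqref{eqn_column} and~\eqref{eqn_J}, the sum of $e^{-\delta w(t,t')}$ over $a\le t\le t'-d$ is $\ll e^{-\delta J/12}\log n$, which is at most $1/2$ for large $n$. The sum of $Z$ over all chains is therefore $\ll\exp(g_{\lambda'}(\ell^*))$. This proves~\eqref{eqn_regular} and Proposition~\ref{prp_3}, and completes the proofs of both theorems.\qed

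\section{Open problems}
\begin{enumerate}
\item Determine the maximal and minimal orders of $\mathcal R(N)$. We have shown that $\limsup\mathcal R(N)=\infty$ and that $|\log\mathcal R(N)|\ll(\log\log\log N)^2$. We have not decided whether $\liminf\mathcal R(N)=0$.
\item Give an effective version of Theorem~\ref{thm_main}.
\item Find the corresponding asymptotic formula for the equation $a\,s_{q_1}(n)=b\,s_{q_2}(n)$ in arbitrary multiplicatively independent bases. Our proof uses the inequality $\gamma_2+\gamma_3>1$, and its analogue cannot be expected for strongly biased digits.
\end{enumerate}

\end{document}
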